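\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Prob}{\mathsf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\al}{\operatorname{al}}

\title{Worst-Case Information Design in Large Anonymous Games\\ Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A designer chooses what the players of a nonatomic game learn about the state. If she can also choose the equilibrium, her problem is a finite program over Bayes correlated Wardrop equilibria. We prove that, if she must guard against the worst equilibrium, her problem is uncomputable. This holds with one population, two states and affine costs, and also in symmetric two-player games. For every $\varepsilon>0$, no algorithm separates the following two cases. In the first, some finite information structure keeps all players away from a given set of actions in every equilibrium. In the second, every information structure has an equilibrium in which an expected fraction at least $1-\varepsilon$ of the players uses these actions. It follows that the lowest total cost the designer can guarantee cannot be approximated within any constant factor, and that nearly optimal information structures have no computable size bound. The proof builds a game that forces a successful information structure to resemble a finite action of a group. It then applies the undecidability theorem behind the refutation of the Aldous--Lyons conjecture.

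\medskip\noindent\textsc{Keywords}: adversarial equilibrium selection, Bayes correlated equilibrium, full implementation, information design, nonatomic games, undecidability, Wardrop equilibrium.
\end{abstract}

\section{Introduction}

A navigation service decides which drivers hear about an accident. A platform decides which users learn the quality of a new standard. Such a designer controls the information of a large population, but not the equilibrium that the population then plays.

If she can count on her preferred equilibrium, her problem is well understood. Koessler, Scarsini and Tomala (2025) introduce Bayes correlated Wardrop equilibria, which describe the attainable outcomes by finitely many obedience inequalities. They show that an optimal one randomizes over a bounded number of flows. They also show that, under complete information and with a convex potential, all these equilibria are mixtures of Wardrop equilibria and have the same costs. In a sequel, Koessler, Scarsini and Tomala (2026) use convexity to solve the problem of equilibrium selection. With a strictly convex potential in every state, each information structure has a unique equilibrium outcome. With a convex potential, all its equilibria have the same expected total cost.

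What can the designer guarantee in other games? One would like a counterpart of the obedience inequalities: a finite program, possibly much larger, whose value is the best she can secure in the worst equilibrium. Morris, Oyama and Takahashi (2024) found such conditions for supermodular games with two actions.

We prove that no effective description of this kind exists in general, even an approximate one (Theorem~\ref{th:main}). Suppose the designer wants to minimize the expected flow on a given set of actions. Her guarantee lies in $[0,1]$, so the constant answer $1/2$ has error at most $1/2$. No algorithm achieves a smaller uniform error, even for games with one population, two states and affine costs. The same is true of two-player games. Moreover, nothing can replace the revelation principle by a computable bound on the number of signals (Corollary~\ref{co:size}).

The proof starts from an undecidable question about permutations of finite sets. A solution to that question is easily turned into an information structure. The difficulty is the converse, because the designer may use arbitrary noisy signals that look nothing like permutations. We give each player a bit that does not affect her own cost, so that the worst equilibrium can color the types at will. The other components of an action are rewarded for reporting conditional expectations, and these reports test the coloring. Our main step shows that an information structure that passes the tests for every coloring yields a finite set with permutations that nearly solves the original question (Proposition~\ref{pr:test}). Otherwise one coloring causes failures in every part of the type space that is nearly common knowledge (Proposition~\ref{pr:local}). A chain of alarms then spreads the failures to almost everyone.

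\subsection*{Related literature}

Bergemann and Morris (2016) characterize the outcomes that arise in some equilibrium of some information structure. Mathevet, Perego and Taneva (2020) formulate the design problem in terms of belief hierarchies and allow adversarial selection. Hoshino (2022), Li, Song and Zhao (2023), Morris et al.\ (2024) and Inostroza and Pavan (2025) solve it in particular classes of games. The closest work in the nonatomic setting is Koessler et al.\ (2026, Theorems 5.5 and 5.9), whose model we use.

Computational lower bounds for signaling typically take the form of NP-hardness; see Bhaskar, Cheng, Ko and Swamy (2016) for public signals in routing games. Gensbittel, P\k{e}ski and Renault (2022) show that no finite family of information structures approximates all the others in all zero-sum games at once. Our result concerns one game at a time. We know of no earlier uncomputability result for the value of a static information design problem.

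The undecidability theorem that we use is due to Bowen, Chapman, Lubotzky and Vidick (2024) and Bowen, Chapman and Vidick (2025). It builds on Ji, Natarajan, Vidick, Wright and Yuen (2020). Several other ideas are borrowed. Eliciting higher-order expectations by quadratic scoring on a grid appears in Dekel, Fudenberg and Morris (2006). The alarms propagate in the manner of Rubinstein (1989) and Monderer and Samet (1989). Lemma~\ref{le:nodes} constructs an approximate version of the common part of G\'acs and K\"orner (1973). Its proof adapts the decomposition into expanders of Kun (2016). The idea of studying the maps induced on the parts of such a decomposition is related to Kun and Thom (2019).

\subsection*{Organization of the paper}

Section~\ref{se:model} defines the design problem and states the main theorem. Section~\ref{se:tests} shows how conditional expectations can test an information structure. Section~\ref{se:game} builds the game and proves the theorem. Section~\ref{se:cons} draws consequences. Appendix~\ref{se:symbols} lists the main symbols.

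\subsection*{Notation}

For $u\in\mathbb{R}$, let $u_+=\max\{u,0\}$ and $[u]=\min\{u_+,1\}$. For a signed measure $\nu$ on a countable set, $\|\nu\|$ is the sum of the absolute values of its masses. The symbol $\triangle$ denotes symmetric difference. Constants hidden in $O(\cdot)$ depend only on the pattern problem fixed in Section~\ref{se:tests}, and can be computed from it.

\section{Information design in nonatomic games}\label{se:model}

We consider the following subclass of the Bayesian nonatomic games of Koessler et al.\ (2025).

\begin{definition}
An \emph{affine game} $\Gamma$ has one population of mass one, a finite action set $\cA$, a finite state set $\Theta$ with a rational prior, and rational numbers $C(a,b,\theta)\ge0$. Under the flow $y\in\Delta(\cA)$, the cost of action $a$ in state $\theta$ is
\[
c_a(y,\theta)=\sum_{b\in\cA}C(a,b,\theta)\,y_b .
\]
\end{definition}

This is a routing game on parallel links with nondecreasing, nonseparable costs. The array $C$ also defines a symmetric two-player game, in which playing $a$ against $b$ costs $C(a,b,\theta)$.

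The next definition follows Wu, Amin and Ozdaglar (2021) and Koessler et al.\ (2026), except that signal sets may be infinite.

\begin{definition}
An \emph{information structure} divides the population into finitely many groups of positive mass. It specifies a countable signal set for each group, and a joint law of the state and the signals that agrees with the prior. All members of a group observe its signal. A \emph{type} is a pair (group, signal) of positive probability. The structure is \emph{finite} if it has finitely many types.

A \emph{strategy} assigns a distribution over actions to each type. The realized flow is the average of the groups' distributions, weighted by their masses. A strategy is a \emph{$\rho$-equilibrium} if each type uses only actions whose conditional expected cost is within $\rho$ of the minimum. An \emph{equilibrium} is a $0$-equilibrium.
\end{definition}

The designer wants to keep the players away from a set $\cB\subseteq\cA$ of \emph{bad} actions. Her guarantee is
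\[
\val(\Gamma,\cB)=\inf_{\text{finite information structures}}\ \ \sup_{\text{equilibria}}\ \E\Big(\sum_{a\in\cB}y_a\Big).
\]

\begin{theorem}\label{th:main}
There is an algorithm that takes a Turing machine $M$ and a rational $\varepsilon>0$, and outputs an affine game $\Gamma$ with two equally likely states, a set $\cB$ of bad actions and a rational $\rho>0$, with the following properties.
\begin{enumerate}
\item[\rm(a)] If $M$ halts, there is a finite information structure with two groups under which no type uses a bad action in any $\rho$-equilibrium.
\item[\rm(b)] If $M$ does not halt, every information structure, finite or not, has an equilibrium in which the expected flow on bad actions is at least $1-\varepsilon$.
\end{enumerate}
The same statements hold for the associated two-player game with countable signal sets, where the flow on $\cB$ is the fraction of the two players who choose a bad action.
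\end{theorem}

We treat both versions together. A \emph{type space} is a law of $(\theta,T,T')$, where $T$ and $T'$ take values in a countable set and exchanging them leaves the law unchanged. In the nonatomic game, draw two groups independently according to their masses, independently of the state and the signals, and let $T,T'$ be their types. In the two-player game, tag each signal with the name of its player and list the two in random order.

In both cases the conditional expected cost of action $a$ for type $t$ is
\begin{equation}\label{eq:cost}
\E\big(C(a,b,\theta)\mid T=t\big),
\end{equation}
where $b$ is drawn from the strategy of $T'$. The expected flow on $\cB$ is the probability that $T$ chooses a bad action. We will prove (b) for every type space.

\section{Testing an information structure}\label{se:tests}

This section involves no incentives. It presents the undecidable problem and translates it into identities between conditional expectations.

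\begin{definition}
A \emph{pattern problem} consists of a nonempty finite set $S$, a finite set $W$ of words in the alphabet $S$, and a family $\cR$ of subsets of $W$. A \emph{model} is a nonempty finite set $V$ with an involution $v\mapsto vs$ for each $s\in S$; fixed points are allowed. Words act from left to right. The \emph{pattern} of $v\in V$ is $\{w\in W: vw=v\}$. The point $v$ is \emph{admissible} if its pattern belongs to $\cR$.
\end{definition}

\begin{proposition}[Bowen et al., 2024, 2025]\label{pr:bclv}
There is an algorithm that maps each Turing machine $M$ to a pattern problem and a rational $\gamma>0$ with the following properties. If $M$ halts, then some model has only admissible points. If $M$ does not halt, then in every model at least a fraction $\gamma$ of the points is inadmissible.
\end{proposition}

The cited papers state this for \emph{subgroup tests}; it is the composition of their reduction from machines to tailored games with their reduction from tailored games to tests. In a subgroup test, generators act on a finite set by arbitrary permutations, and words may contain inverses. A uniformly random point must satisfy a condition on its pattern, drawn at random from a finite list. If $M$ halts, some finite action passes with probability one. Otherwise every finite action passes with probability at most $1-\gamma$, where $\gamma$ is computed from $M$.

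To obtain our formulation, let $\cR$ consist of the patterns that satisfy all conditions of positive probability. Then replace each generator by a product $s's''$ of two involutions, and its inverse by $s''s'$. Nothing is lost, since every permutation of a finite set is a product of two involutions.

From now on, fix a pattern problem. Put
\[
\Sigma=S\cup\{0\},\qquad k=|\Sigma|,\qquad m=2|W|+1,\qquad \lambda=\frac{1}{10mk^2},
\]
and let $v0=v$ in every model. Given arbitrary maps $v\mapsto vw$, $w\in W$, on a finite set, there is a function $j$ with values in $\{1,\dots,m\}$ such that $j(vw)\ne j(v)$ whenever $vw\neq v$. Indeed, every subgraph of the graph with edges $\{v,vw\}$ has a vertex of degree at most $2|W|$, so greedy coloring applies. We call such a function \emph{separating}.

\begin{definition}
A \emph{layout} consists of countable sets $\cX$ of \emph{hubs} and $\cZ$ of \emph{spokes}, a finite measure $\nu$ on $\cX\times\cZ$, a \emph{label} $\ell:\cX\to[0,1]$ and a \emph{role} $\sigma:\cZ\to\Sigma$. A \emph{coloring} is a function $f:\cX\to[0,1]$.
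\end{definition}

Write $\nu(x)$ and $\nu(z)$ for the marginal masses. For $g:\cX\to[0,1]$ and $h:\cZ\to[0,1]$, define
\[
Pg(z)=\sum_x\frac{\nu(x,z)}{\nu(z)}g(x),\qquad
Qh(x)=\sum_z\frac{\nu(x,z)}{\nu(x)}h(z),
\]
with value $0$ at points of mass zero. For $s\in\Sigma$, let
\[
Q_sh=\big[k\,Q(\one\{\sigma=s\}h)\big],\qquad A_s=Q_sP .
\]
For each word $w$, define $g_w$ recursively by
\begin{equation}\label{eq:transport}
g_\emptyset=A_0g,\qquad g_{sw}=A_0\big[2A_sg_w-g_w\big].
\end{equation}
The \emph{discrepancy} of a coloring $f$ is the following function on $\cX$:
\begin{equation}\label{eq:L}
\begin{split}
L_\nu f={}&\sum_{s\in\Sigma}\Big|Q\one\{\sigma=s\}-\frac1k\Big|
+\sum_{s\in\Sigma}\big|Q_s\big((Pf)^2\big)-(A_sf)^2\big|
+\sum_{s\in S}\big|f_\emptyset+f_s-2A_sf_\emptyset\big|\\
&+\min_{R\in\cR}\Big\{\sum_{w\in R}|f_w-f_\emptyset|
+\sum_{w\in W\setminus R}\big(\lambda-|\ell_w-\ell_\emptyset|\big)_+\Big\}.
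\end{split}
\end{equation}
The minimum is read as $\lambda$ if $\cR$ is empty. Let $D_\nu(f)=\int L_\nu f\,d\nu$.

The first term asks each hub to regard the roles as equally likely. The second asks her to know what a spoke of each role expects the color to be. The third will force a spoke to hesitate between at most two classes of hubs. In the last term, the coloring refutes false claims that $vw=v$, while claims that $vw\ne v$ must be backed by the label.

\begin{proposition}\label{pr:test}
\begin{enumerate}
\item[\rm(a)] Let $V$ be a model with only admissible points. Let $\ell:V\to[0,1]$ satisfy $|\ell(vw)-\ell(v)|\ge\lambda$ whenever $w\in W$ and $vw\ne v$. Draw $v\in V$ and $s\in\Sigma$ independently and uniformly. Let $\nu$ be a positive multiple of the joint law of the hub $v$ and the spoke $(s,\{v,vs\})$, whose role is $s$. Then $L_\nu f=0$ for every coloring $f$.
\item[\rm(b)] Suppose that in every model at least a fraction $\gamma$ of the points is inadmissible. There is a rational $\delta>0$, computable from the pattern problem and $\gamma$, such that every layout has a coloring $f$ with $D_\nu(f)\ge\delta\|\nu\|$.
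\end{enumerate}
\end{proposition}

The proof of (b) uses three lemmas. The first allows small changes in the layout. The second groups the hubs into classes, which we call nodes. The third shows that each role pairs the nodes.

\begin{lemma}\label{le:stable}
Consider two layouts that differ only in their measures $\nu$ and $\nu'$. For every coloring $f$,
\[
\int|L_\nu f-L_{\nu'}f|\,d\nu=O(\|\nu-\nu'\|)
\quad\text{and}\quad
|D_\nu(f)-D_{\nu'}(f)|=O(\|\nu-\nu'\|).
\]
\end{lemma}

\begin{proof}
Let $Q'$ be the operator associated with $\nu'$. For $h':\cZ\to[0,1]$,
\[
\nu(x)\big(Qh'(x)-Q'h'(x)\big)=\sum_z(\nu-\nu')(x,z)\big(h'(z)-Q'h'(x)\big).
\]
Hence $\int|Qh-Q'h'|\,d\nu\le\int|h-h'|\,d\nu+\|\nu-\nu'\|$. The same holds for $P$. Formula \eqref{eq:L} is a fixed finite composition of Lipschitz maps and of the operators $P$ and $Q$, which are always applied to functions with values in $[0,1]$. The first estimate follows by induction. The second follows because $L_{\nu'}f=O(1)$.
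\end{proof}

\begin{lemma}\label{le:nodes}
Let $X$ and $Z$ take finitely many values, let $Ag(X)=\E(\E(g(X)\mid Z)\mid X)$, and let $\alpha>0$. Suppose that
\[
\E\big|\E(g(X)\mid Z)-Ag(X)\big|\le\alpha
\]
for every $g$ with values in $[0,1]$. Then there is a function $N$ of $X$ such that, for every such $g$,
\[
\E\big|Ag(X)-\E(g(X)\mid N)\big|\le72\sqrt\alpha .
\]
\end{lemma}

\begin{proof}
Discard values of probability zero. Conditionally on $Z$, let $X'$ be an independent copy of $X$. The pair $(X,X')$ is exchangeable and $Ag(x)=\E(g(X')\mid X=x)$. The hypothesis gives
\begin{equation}\label{eq:invariant}
\E|Ag(X)-Ag(X')|\le2\alpha .
\end{equation}
For sets $B,H$ of values of $X$, write $|B|=\Prob(X\in B)$ and $e(B,H)=\Prob(X\in B,\,X'\in H)$. Let $\varphi=\sqrt\alpha$.

\emph{The partition.} Let $U_1$ be the set of all values. While $U_i$ is nonempty, choose $B_i$ of least probability among the nonempty subsets $B$ of $U_i$ with $e(B,U_i\setminus B)\le\varphi|B|$. Such a subset exists, since $U_i$ is one. Put $U_{i+1}=U_i\setminus B_i$. Let $N(x)$ be the index of the part containing $x$. Then
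\begin{equation}\label{eq:boundary}
\Prob\big(N(X)\ne N(X')\big)\le2\varphi,
\end{equation}
and, by minimality,
\begin{equation}\label{eq:expand}
e(H,U_i\setminus H)\ge\varphi|H|\qquad\text{for all }H\subseteq U_i\text{ with }|H|<|B_i|.
\end{equation}

\emph{Nearby sets with smaller boundaries.} Let $h_i=A\one_{B_i}$, so that $\sum_ih_i=1$. Apply \eqref{eq:invariant} to $g=\sum_i\xi_i\one_{B_i}$, where the $\xi_i$ are independent fair bits. For any real numbers $d_i$ we have $\E|\sum_i\xi_id_i|\ge\frac12\max_i|d_i|$, as is seen by conditioning on all bits but one. Therefore
\[
\E\max_i|h_i(X)-h_i(X')|\le4\alpha .
\]
For $t\in[\frac12,\frac34]$ the sets $B_i'=\{h_i>t\}$ are disjoint, since at each point at most one $h_i$ exceeds $\frac12$. Averaging over $t$ in this interval, we find one for which
\begin{equation}\label{eq:sharp}
\sum_ie\big(B'_i,(B'_i)^c\big)\le16\alpha .
\end{equation}
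By \eqref{eq:boundary}, $\E(1-h_{N(X)}(X))\le2\varphi$. Markov's inequality gives $\sum_i|B_i\setminus B_i'|\le8\varphi$. A point of $B_i'\setminus B_i$ lies in $B_j\setminus B'_j$ for some $j$, so also $\sum_i|B'_i\setminus B_i|\le8\varphi$.

\emph{Sets with small boundary are nearly unions of parts.} Take any set $F$. For each $i$, choose $F_i\in\{F,F^c\}$ with $|F_i\cap B_i|\le|B_i|/2$, and let $H_i=F_i\cap B'_i\cap U_i$. If $|H_i|\ge|B_i|$, then $|B'_i\setminus B_i|\ge|B_i|/2\ge|F_i\cap B_i|$. Otherwise \eqref{eq:expand} gives
\[
\varphi|H_i|\le e\big(B'_i,(B'_i)^c\big)+e(F_i\cap B'_i,F_i^c),
\]
and we use $F_i\cap B_i\subseteq H_i\cup(B_i\setminus B'_i)$. Summing over $i$ and using \eqref{eq:sharp}, we get
\[
\sum_i|F_i\cap B_i|\le16\varphi+\frac{16\alpha+\E|\one_F(X)-\one_F(X')|}{\varphi}.
\]
The left side is the $L^1$ distance from $\one_F$ to an indicator that depends only on $N$. Take $F=\{Ag>u\}$ and integrate over $u\in[0,1]$. By \eqref{eq:invariant}, $Ag$ is within $16\varphi+18\alpha/\varphi=34\sqrt\alpha$ of a function of $N$. Hence it is within $68\sqrt\alpha$ of $\E(Ag\mid N)$.

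Finally, let $h$ be the sign of $\E(Ag-g\mid N)$, viewed as a function of $X$. By exchangeability and \eqref{eq:boundary},
\[
\E\big|\E(Ag-g\mid N)\big|=\E\big(g(X)(h(X')-h(X))\big)\le4\varphi .
\]
Adding the two bounds proves the lemma.
\end{proof}

\begin{lemma}\label{le:pairs}
Let $N$ and $Z$ take finitely many values, with $N\in\cN$, and let $\alpha>0$. Suppose that for every $g:\cN\to[0,1]$ there is $h:\cN\to[0,1]$ such that
\[
\E\big|g(N)+h(N)-2\E(g(N)\mid Z)\big|\le\alpha .
\]
Then there is a map $\pi:\cN\to\cN$ with the following properties.
\begin{enumerate}
\item[\rm(i)] $\E|g(N)+g(\pi N)-2\E(g(N)\mid Z)|=O(\sqrt\alpha)$ for every $g:\cN\to[0,1]$.
\item[\rm(ii)] The laws of $(N,\pi N)$ and $(\pi N,N)$ differ by $O(\sqrt\alpha)$ in norm.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\alpha\le1$. Let $q_i=\Prob(N=i\mid Z)$. Since $h\ge0$, every $g$ satisfies $\E(g(N)-2\sum_iq_ig(i))_+\le\alpha$. Choose the values $g(i)$ independently, equal to $1$ with probability $\kappa=\sqrt\alpha$ and to $0$ otherwise. Restricting to the event $g(N)=1$ and using Jensen's inequality, we get $\kappa\,\E(1-2q_N-2\kappa)_+\le\alpha$. Thus
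\[
\E\,\psi\le3\sqrt\alpha,\qquad\text{where }\ \psi=\sum_iq_i(1-2q_i)_+ .
\]

Fix the value of $Z$ and order the probabilities as $q_{(1)}\ge q_{(2)}\ge\cdots$. From the third one on they are at most $1/3$, so these sum to at most $3\psi$. Also $q_{(2)}(1-2q_{(2)})\le\psi$, so either $q_{(2)}\le2\psi$ or $q_{(2)}\ge\frac12-2\psi$. In the first case $q_{(1)}\ge1-5\psi$. In the second case both $q_{(1)}$ and $q_{(2)}$ are at least $\frac12-2\psi$.

Hence there is a pair of points, determined by $Z$ and possibly equal, with the following property. We can list it in uniformly random order as $(I,I')$, coupled with $N$ so that $\Prob(N\ne I\mid Z)\le5\psi$. The pair $(I,I')$ is exchangeable, $\Prob(N\ne I)=O(\sqrt\alpha)$, and
\begin{equation}\label{eq:pair}
\E\big|g(I)+g(I')-2\E(g(N)\mid Z)\big|=O(\sqrt\alpha)\qquad\text{for every }g.
\end{equation}

By the hypothesis and \eqref{eq:pair}, for every $g$ there is $h$ with $\E|g(I')-h(N)|=O(\sqrt\alpha)$. Conditionally on $N$, let $I''$ be an independent copy of $I'$. Then $\E|g(I')-g(I'')|=O(\sqrt\alpha)$ for every $g$. Choosing the values of $g$ to be independent fair bits gives $\Prob(I'\ne I'')=O(\sqrt\alpha)$.

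Let $\pi i$ be a most likely value of $I'$ given $N=i$. Then $\Prob(I'\ne\pi N)\le\Prob(I'\ne I'')$. So $(N,\pi N)=(I,I')$ outside an event of probability $O(\sqrt\alpha)$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:test}]
(a) In this layout $Pg(s,\{v,vs\})=A_sg(v)=(g(v)+g(vs))/2$. Thus $A_0$ is the identity, and \eqref{eq:transport} gives $g_w(v)=g(vw)$. The three sums in \eqref{eq:L} vanish. The last term vanishes when $R$ is the pattern of $v$.

(b) We may assume $\|\nu\|=1$. Let $\delta\in(0,1)$ and suppose that $D_\nu(f)<\delta$ for every $f$. We construct a model in which the fraction of inadmissible points is $O(\delta^{1/8})$. This is a contradiction once $\delta$ is below a computable threshold.

\emph{Step 1: balancing.} First replace $\nu$ by a probability with finite support, at distance at most $\delta$. By Lemma~\ref{le:stable}, the first sum in \eqref{eq:L} still has integral $O(\delta)$. Next, for each $x$ and $s$, rescale the mass joining $x$ to spokes of role $s$ so that it equals $\nu(x)/k$. If there is no such mass, join $x$ to a new spoke of role $s$. The norm of this change equals the integral just mentioned. By Lemma~\ref{le:stable}, the new layout satisfies
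\begin{equation}\label{eq:small}
D_\nu(f)=O(\delta)\qquad\text{for every }f.
\end{equation}
Let $(X,Z_s)$ have the law $\nu$ conditioned on role $s$. The law of $X$ does not depend on $s$, and
\[
Pg(Z_s)=\E(g(X)\mid Z_s),\qquad Q_sh(X)=\E(h(Z_s)\mid X).
\]
In particular, each $A_s$ is a linear contraction of $L^1$.

\emph{Step 2: nodes.} The summands of the second sum in \eqref{eq:L} are now the conditional variances of $Pf(Z_s)$ given $X$. By \eqref{eq:small},
\begin{equation}\label{eq:known}
\E|Pf(Z_s)-A_sf(X)|=O(\delta^{1/2})\qquad\text{for all }f\text{ and }s .
\end{equation}
Lemma~\ref{le:nodes}, applied to $(X,Z_0)$, gives a function $N$ of $X$ with values in a finite set $\cN$ of nodes. Writing $\bar g(i)=\E(g(X)\mid N=i)$, we have
\begin{equation}\label{eq:A0}
\E|A_0g(X)-\bar g(N)|=O(\delta^{1/4})\qquad\text{for every }g:\cX\to[0,1].
\end{equation}

\emph{Step 3: maps between nodes.} Fix $s\in S$ and $g:\cN\to[0,1]$, and take the coloring $f=g(N)$. By \eqref{eq:A0} and \eqref{eq:known}, the following hold up to $O(\delta^{1/4})$ in $L^1$:
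\[
f_\emptyset\approx g(N),\qquad f_s\approx h(N)\ \text{ for some }h:\cN\to[0,1],\qquad A_sf_\emptyset\approx\E(g(N)\mid Z_s).
\]
By \eqref{eq:small} and the third sum in \eqref{eq:L}, Lemma~\ref{le:pairs} applies to $(N,Z_s)$ with $\alpha=O(\delta^{1/4})$. Let $\pi_s$ be the resulting map. Write $is=\pi_si$, and define $iw$ for words from left to right.

We claim that, for every $g:\cX\to[0,1]$ and every suffix $w$ of a word of $W$,
\begin{equation}\label{eq:follow}
\E|g_w(X)-\bar g(Nw)|=O(\delta^{1/8}).
\end{equation}
For the empty word this is \eqref{eq:A0}. Suppose it holds for $w$, and put $h(i)=\bar g(iw)$. Condition on $X$ in Lemma~\ref{le:pairs}(i). It follows that $2A_sg_w-g_w$ is within $O(\delta^{1/8})$ of $h(Ns)=\bar g(Nsw)$ in $L^1$. Truncation to $[0,1]$ does not increase this distance. By \eqref{eq:A0}, applying $A_0$ adds $O(\delta^{1/4})$. This proves the claim.

\emph{Step 4: patterns.} Let $j$ be a separating function for the maps $i\mapsto iw$ on $\cN$, and take $f=\lambda j(N)$. In the last term of \eqref{eq:L}, replace $f_w$ by $\lambda j(Nw)$ and $\ell_w$ by $\bar\ell(Nw)$, also for $w=\emptyset$. By \eqref{eq:follow}, this changes its expectation by $O(\delta^{1/8})$.

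After the replacement, any $R$ different from $\{w\in W:Nw=N\}$ gives a value at least $\lambda$. Indeed, either some $w\in R$ moves $N$, or some $w\notin R$ fixes it. Therefore \eqref{eq:small} implies
\begin{equation}\label{eq:admissible}
\Prob\big(\{w\in W:Nw=N\}\notin\cR\big)=O(\delta^{1/8}).
\end{equation}

\emph{Step 5: a model.} Let $q$ be the law of $N$. For a large integer $J$, put
\[
V=\{(i,u)\in\cN\times\mathbb{Z}:\ 1\le u\le Jq(i)\}.
\]
Call $(i,u)$ \emph{regular for $s$} if $iss=i$ and $(is,u)\in V$. Set $(i,u)s=(is,u)$ at regular points, and let $s$ fix all other points. This is an involution of $V$.

As $J\to\infty$, the fraction of points that are not regular for $s$ tends to
\[
\sum_i\big(q(i)-q(is)\one\{iss=i\}\big)_+ .
\]
The two terms in each summand are the masses that the two laws in Lemma~\ref{le:pairs}(ii) give to the pair $(i,is)$. So the sum is $O(\delta^{1/8})$.

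Each involution preserves the uniform distribution on $V$. Hence, for large $J$, all but a fraction $O(\delta^{1/8})$ of the points take only regular steps along all words of $W$. For such a point, $(i,u)w=(iw,u)$, so its pattern is $\{w\in W:iw=i\}$. The law of the first coordinate of a uniform point tends to $q$. By \eqref{eq:admissible}, the fraction of inadmissible points is $O(\delta^{1/8})$.
\end{proof}

Proposition~\ref{pr:test}(b) gives only a small average discrepancy, which could be confined to a small part of the layout. The next proposition shows that a single coloring works in all nearly closed parts at once. The reason is that a nearly maximal coloring cannot be improved much on any of them.

\begin{proposition}\label{pr:local}
Under the assumption of Proposition~\ref{pr:test}(b), for every layout and every $\zeta>0$ there is a coloring $f$ such that, for all $U\subseteq\cX$ and $U'\subseteq\cZ$,
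\[
\int_{U\times\cZ}L_\nu f\,d\nu\ \ge\ \delta\,\nu(U\times\cZ)-O(\beta)-\zeta,
\qquad\text{where }\ \beta=\nu\big((U\times\cZ)\,\triangle\,(\cX\times U')\big).
\]
\end{proposition}

\begin{proof}
Choose $f$ within $\zeta$ of the supremum of $D_\nu$. Let $\nu_1$ and $\nu_2$ be the restrictions of $\nu$ to $U\times U'$ and to $U^c\times(U')^c$. Then $\|\nu-\nu_1-\nu_2\|=\beta$. The two restrictions share no hub and no spoke. So Lemma~\ref{le:stable} gives, for every coloring $g$,
\[
\big|D_\nu(g)-D_{\nu_1}(g)-D_{\nu_2}(g)\big|=O(\beta),
\qquad
\Big|\int_{U\times\cZ}L_\nu g\,d\nu-D_{\nu_1}(g)\Big|=O(\beta).
\]
Moreover, $D_{\nu_1}(g)$ depends only on the values of $g$ on $U$, and $D_{\nu_2}(g)$ only on its other values.

By Proposition~\ref{pr:test}(b), there is $g$ with $D_{\nu_1}(g)\ge\delta\|\nu_1\|$, and we may take $g=f$ outside $U$. The inequality $D_\nu(f)\ge D_\nu(g)-\zeta$ yields
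\[
D_{\nu_1}(f)\ge\delta\|\nu_1\|-O(\beta)-\zeta .
\]
Since $\|\nu_1\|\ge\nu(U\times\cZ)-\beta$, the result follows.
\end{proof}

\section{Worst-case equilibria}\label{se:game}

We now build a game in which the players evaluate \eqref{eq:L} and raise an alarm when it is not small. Given $M$, take the pattern problem and the number $\gamma$ of Proposition~\ref{pr:bclv}, and compute the threshold $\delta$ from the proof of Proposition~\ref{pr:test}(b). Let $n$ be a large even integer, to be chosen at the end, and put
\[
\eta=1/n^2,\qquad\rho=\eta^2/4,\qquad G=\{0,\eta,2\eta,\dots,1\}.
\]
We require $\eta<\lambda m$, which implies $\eta<1/40$. Fix distinct nonzero integers $d_s$, $s\in\Sigma$, with sum zero and $|d_s|\le k^2$. For instance, take $1,\dots,k-1$ and $-k(k-1)/2$.

The states are $0$ and $1$, with equal probabilities. An action $a$ consists of a bit and an ordered list of \emph{reports} $a_r\in G$. Each report $r$ has a \emph{weight} $\omega_r(b)\in\{0,1\}$ and a \emph{target} $\tau_r(b,\theta)\in[0,1]$. These depend on the other action $b$ only through its bit and the reports that precede $r$. The cost is
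\begin{equation}\label{eq:C}
C(a,b,\theta)=\sum_r\omega_r(b)\big(a_r-\tau_r(b,\theta)\big)^2 .
\end{equation}
In particular, a player's bit does not affect her own cost. The reports are the following.

\begin{enumerate}
\item[(i)] The \emph{first report} has weight $1$ and target $\theta$. An action is a \emph{spoke of role $s$} if its first report is at distance less than $2\lambda m$ from $\frac12+4\lambda md_s$. These intervals are disjoint. Every other action is a \emph{hub}.

\item[(ii)] The \emph{contact report} has weight $1$ and target $\one\{b\text{ is a hub}\}$.

\item[(iii)] There is one \emph{evaluation report} for each application of $P$ or $Q$ in \eqref{eq:L}, with inner applications listed first. A $P$-report has weight $\one\{b\text{ is a hub}\}$. A $Q$-report has weight $\one\{b\text{ is a spoke}\}$. When the weight is one, the target is the argument of that operator, evaluated at $b$. This means that we replace $f$ by the bit of $b$, $\ell$ by its first report, $\sigma$ by its role, and the outputs of inner applications of $P$ and $Q$ by its corresponding reports. The same substitutions in the whole of \eqref{eq:L} define a number $\widehat L(a)$ for every action $a$.

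\item[(iv)] There are \emph{alarm reports} $r_1,\dots,r_{n+1}$. Let $K$ be the constant of Lemma~\ref{le:evaluate} below, and define
\[
\al_0(a)=\one\{\widehat L(a)>K\eta\},\qquad \al_i(a)=\one\{a_{r_i}>0\}\quad(1\le i\le n+1).
\]
The target of $r_i$ is $\al_{i-1}(b)$. Its weight is $\one\{b\text{ is a hub}\}$ for odd $i$, and $\one\{b\text{ is a spoke}\}$ for even $i$.
\end{enumerate}

A hub is \emph{bad} if $\al_n=1$ or its contact report exceeds $2/3$. A spoke is \emph{bad} if $\al_{n+1}=1$ or its contact report is below $1/3$. This completes the definition of $\Gamma$ and $\cB$.

Fix a type space and a strategy. Let $\mu_r(t)$ be the expectation of the target of $r$, given that $T=t$ and that the weight is one. We call it the \emph{mean} of $r$ at $t$, and set it to $0$ if the conditioning event is null. By \eqref{eq:cost} and \eqref{eq:C}, the expected cost of $a$ for type $t$ equals, up to a term that does not depend on $a$,
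\begin{equation}\label{eq:score}
\sum_r\Prob(\omega_r=1\mid T=t)\,\big(a_r-\mu_r(t)\big)^2 .
\end{equation}

\begin{lemma}\label{le:evaluate}
There is an integer $K$, computable from the pattern problem alone, with the following property. Consider a strategy in which each type uses only hubs, or only spokes of one role. Let $\cX$ and $\cZ$ be the sets of types of these two kinds, let $\sigma$ be the role, and let $\nu(x,z)=\Prob(T=x,T'=z)$. Let $f(x)$ be the probability that $x$ chooses the bit $1$. Let $\ell(x)\in[0,1]$ be within $\eta$ of every first report used by $x$.

Suppose that the $P$-reports of every $z$ with $\nu(z)>0$, and the $Q$-reports of every $x$ with $\nu(x)>0$, are within $\eta$ of their means. Then $|\widehat L(a)-L_\nu f(x)|\le K\eta$ whenever $\nu(x)>0$ and $x$ uses $a$.
\end{lemma}

\begin{proof}
The type space is symmetric. Hence the mean of a $P$-report at $z$ is obtained by applying $P$ to the expected target at each hub type, and likewise for $Q$. The coloring $f$ enters \eqref{eq:L} only through $Pf$, and the mean of the corresponding report is exactly $Pf$.

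Now use induction along the formula, bounding the largest error over types of positive $\nu$-mass and the actions they use. Each report adds at most $\eta$ to the error. Each other operation multiplies it by a Lipschitz constant that does not depend on $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
(a) Let $V$ be a model with only admissible points. Let $j$ be a separating function on $V$, with average $\bar\jmath$, and put $\ell(v)=\frac12+\lambda(j(v)-\bar\jmath)$. Draw $v\in V$ and $s\in\Sigma$ independently and uniformly, and let
\[
\Prob(\theta=1\mid v,s)=\ell(v)+4\lambda md_s .
\]
This number lies in $[0,1]$ and has average $\frac12$. Form two groups of equal mass. The first observes $v$ and the second observes $(s,\{v,vs\})$. In the two-player game, give these signals to the two players.

Consider any $\rho$-equilibrium. By \eqref{eq:score}, a report whose weight is one with probability at least $\frac12$ has squared distance at most $\eta^2/4+2\rho<\eta^2$ from its mean.

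The first group assigns probability $\ell(v)$ to state $1$, which is within $\lambda m$ of $\frac12$. The probability assigned by the second group is within $\lambda m$ of $\frac12+4\lambda md_s$. Since $\eta<\lambda m$, the first group uses only hubs, and the second uses only spokes of role $s$.

Each type therefore meets the opposite kind with probability $\frac12$, or with probability $1$ in the two-player game. So no contact report makes an action bad, and Lemma~\ref{le:evaluate} applies. Its layout is the one in Proposition~\ref{pr:test}(a), so $L_\nu f=0$ whatever the bits are. Hence $\al_0=0$ for all hubs in use.

By induction on $i$, the mean of $r_i$ is zero for the spokes when $i$ is odd, and for the hubs when $i$ is even. These reports are at distance less than $\eta$ from zero, so they are zero. No bad action is used.

(b) Take any type space. Let each type choose, as its first report, a point of $G$ nearest to its probability of state $1$. This determines $\cX$, $\cZ$, $\sigma$ and $\nu$ as in Lemma~\ref{le:evaluate}, and we let $\ell$ be the first report. Let $f$ be the coloring of Proposition~\ref{pr:local} for this layout, with $\zeta=1/n$.

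Each $x\in\cX$ chooses the bit $1$ with probability $f(x)$, and each $z\in\cZ$ chooses the bit $0$. Define the remaining reports in order, each as a point of $G$ nearest to its mean. This is possible because weights and targets depend only on earlier coordinates. By \eqref{eq:score}, the resulting strategy is an equilibrium. All reports are deterministic functions of the type.

For $0\le i\le n+1$, let $E_i$ be the set of pairs $(x,z)$ such that $\al_i(x)=0$ when $i$ is even, and such that $\al_i(z)=0$ when $i$ is odd. If a type reports $0$ for $r_i$, then the mean of $r_i$ is at most $\eta/2$. Thus
\begin{equation}\label{eq:spread}
\nu(E_i\setminus E_{i-1})\le\eta\qquad(1\le i\le n+1).
\end{equation}
The differences $\nu(E_{i-1})-\nu(E_i)$, for $1\le i\le n$, sum to at most one. So one of them is at most $1/n$. For that index,
\[
\nu(E_{i-1}\,\triangle\,E_i)\le1/n+2\eta .
\]
One of these two sets has the form $U\times\cZ$; call it $E$. The other has the form $\cX\times U'$.

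By \eqref{eq:spread}, $\nu(E\setminus E_0)\le n\eta=1/n$. By Lemma~\ref{le:evaluate}, $L_\nu f\le2K\eta$ almost everywhere on $E_0$. Since $L_\nu f=O(1)$ everywhere, $\int_EL_\nu f\,d\nu=O(1/n)$. Proposition~\ref{pr:local} now gives $\delta\,\nu(E)=O(1/n)$. Using \eqref{eq:spread} again,
\[
\nu(E_n)+\nu(E_{n+1})\le2\nu(E)+2(n+1)\eta=O\Big(\frac1{\delta n}\Big).
\]

Finally, consider a type whose actions are not bad. By its contact report, it meets the opposite kind with probability at least $\frac13-\frac\eta2\ge\frac14$. Its probability is therefore at most four times its $\nu$-mass. Hence the probability that $T$ chooses an action outside $\cB$ is at most
\[
4\nu(E_n)+4\nu(E_{n+1})=O\Big(\frac1{\delta n}\Big).
\]
The constant is computable and does not depend on the type space. We choose $n$ so that this bound is at most $\varepsilon$.
\end{proof}

\section{Consequences for full implementation}\label{se:cons}

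The first consequence concerns approximation. It covers the usual objective in routing, the expected total cost $\E(\sum_ay_ac_a(y,\theta))$.

\begin{corollary}\label{co:approx}
Consider affine games with two states.
\begin{enumerate}
\item[\rm(a)] For every $e<1/2$, no algorithm computes $\val(\Gamma,\cB)$ with error at most $e$.
\item[\rm(b)] For every rational $\kappa>1$, no algorithm distinguishes games in which the designer can guarantee an expected total cost at most $1$ from games in which every information structure has an equilibrium with expected total cost at least $\kappa$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), apply Theorem~\ref{th:main} with $\varepsilon<1-2e$. Such an algorithm would decide whether $M$ halts.

For (b), take $\varepsilon=1/2$ and divide $C$ by the number of reports, so that $C\le1$. Then add $2\kappa\one\{b\in\cB\}$ to $C(a,b,\theta)$. This adds the same amount to the cost of every action, so the equilibria are unchanged. The total cost increases by $2\kappa$ times the flow on $\cB$.
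\end{proof}

Part (b) contrasts with the case of a convex potential. There, all equilibria of an information structure have the same expected total cost (Koessler et al., 2026), so adversarial selection costs the designer nothing.

The next corollary rules out two standard tools of information design: a bounded set of canonical signals, and dual certificates showing that the designer can do no better.

\begin{corollary}\label{co:size}
\begin{enumerate}
\item[\rm(a)] There is no computable function of $(\Gamma,\cB)$ that bounds the number of types needed to come within $1/2$ of $\val(\Gamma,\cB)$.
\item[\rm(b)] No recursively enumerable set contains all pairs $(\Gamma,\cB)$ of value at least $3/4$ and no pair of value $0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $\varepsilon=1/4$ in Theorem~\ref{th:main}. Given a bound on the number of types, consider the statement that some information structure within this bound keeps the expected flow on $\cB$ at most $1/2$ in all equilibria. This is a first-order statement about finitely many real numbers, so it is decidable (Tarski, 1951). With a bound as in (a), it would hold exactly when $M$ halts. A set as in (b) would allow us to enumerate the machines that do not halt.
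\end{proof}

Running Tarski's procedure with increasing bounds eventually confirms any true inequality $\val(\Gamma,\cB)<u$ with $u$ rational. Deciding such inequalities is therefore exactly as hard as the halting problem.

Our game contains exact ties, since the bit does not affect its owner's cost. If the designer must also guard against approximate equilibria, the conclusion holds on a whole neighborhood of the game.

\begin{corollary}\label{co:open}
Let $\Gamma'$ be any nonatomic game with the same actions, states and prior as $\Gamma$, whose cost functions are uniformly within $\rho/4$ of those of $\Gamma$. Then both parts of Theorem~\ref{th:main} hold for the $(\rho/2)$-equilibria of $\Gamma'$.
\end{corollary}

\begin{proof}
Every equilibrium of $\Gamma$ is a $(\rho/2)$-equilibrium of $\Gamma'$. Every $(\rho/2)$-equilibrium of $\Gamma'$ is a $\rho$-equilibrium of $\Gamma$.
\end{proof}

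Two states cannot be reduced to one. With a single state, every Wardrop equilibrium remains an equilibrium under every information structure, because players can ignore their signals. The designer's guarantee is then the largest flow on $\cB$ in a Wardrop equilibrium, which Tarski's procedure computes.

Theorem~\ref{th:main} does not settle the problem for exact equilibria of games with generic costs, nor for games with a potential that is not convex. It shows that any effective theory of worst-case information design must restrict the class of games, as convexity and supermodularity do.

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Bergemann, D. and Morris, S. (2016). Bayes correlated equilibrium and the comparison of information structures in games. \emph{Theoretical Economics}, 11:487--522.

Bhaskar, U., Cheng, Y., Ko, Y.~K., and Swamy, C. (2016). Hardness results for signaling in Bayesian zero-sum and network routing games. \emph{ACM Conference on Economics and Computation}. arXiv:1512.03543.

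Bowen, L., Chapman, M., Lubotzky, A., and Vidick, T. (2024). The Aldous--Lyons conjecture I: Subgroup tests. arXiv:2408.00110.

Bowen, L., Chapman, M., and Vidick, T. (2025). The Aldous--Lyons conjecture II: Undecidability. arXiv:2501.00173.

Dekel, E., Fudenberg, D., and Morris, S. (2006). Topologies on types. \emph{Theoretical Economics}, 1:275--309.

G\'acs, P. and K\"orner, J. (1973). Common information is far less than mutual information. \emph{Problems of Control and Information Theory}, 2:149--162.

Gensbittel, F., P\k{e}ski, M., and Renault, J. (2022). Value-based distance between information structures. \emph{Theoretical Economics}, 17. arXiv:2109.06656.

Hoshino, T. (2022). Multi-agent persuasion: Leveraging strategic uncertainty. \emph{International Economic Review}, 63.

Inostroza, N. and Pavan, A. (2025). Adversarial coordination and public information design. \emph{Theoretical Economics}, 20.

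Ji, Z., Natarajan, A., Vidick, T., Wright, J., and Yuen, H. (2020). $\mathrm{MIP}^*=\mathrm{RE}$. arXiv:2001.04383.

Koessler, F., Scarsini, M., and Tomala, T. (2025). Correlated equilibria in large anonymous Bayesian games. \emph{Mathematics of Operations Research}. arXiv:2107.06312.

Koessler, F., Scarsini, M., and Tomala, T. (2026). Information design and full implementation in nonatomic games. arXiv:2502.05920, version of February 2026.

Kun, G. (2016). On sofic approximations of property (T) groups. arXiv:1606.04471.

Kun, G. and Thom, A. (2019). Inapproximability of actions and Kazhdan's property (T). arXiv:1901.03963.

Li, F., Song, Y., and Zhao, M. (2023). Global manipulation by local obfuscation. \emph{Journal of Economic Theory}, 207.

Mathevet, L., Perego, J., and Taneva, I. (2020). On information design in games. \emph{Journal of Political Economy}, 128:1370--1404.

Monderer, D. and Samet, D. (1989). Approximating common knowledge with common beliefs. \emph{Games and Economic Behavior}, 1:170--190.

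Morris, S., Oyama, D., and Takahashi, S. (2024). Implementation via information design in binary-action supermodular games. \emph{Econometrica}, 92:775--813.

Rubinstein, A. (1989). The electronic mail game: Strategic behavior under ``almost common knowledge''. \emph{American Economic Review}, 79:385--391.

Tarski, A. (1951). \emph{A Decision Method for Elementary Algebra and Geometry}. University of California Press.

Wu, M., Amin, S., and Ozdaglar, A. (2021). Value of information in Bayesian routing games. \emph{Operations Research}, 69:148--163.

\endgroup

\appendix
\section{List of symbols}\label{se:symbols}

\begin{tabular}{p{.17\textwidth}p{.75\textwidth}}
$\cA$, $\cB$ & actions and bad actions\\
$A_s$ & the operator $Q_sP$\\
$\al_i$ & alarm of round $i$\\
$C$ & cost array, defined in \eqref{eq:C}\\
$D_\nu(f)$ & integral of the discrepancy\\
$f$, $\ell$ & coloring and label\\
$g_w$ & transport of $g$ along the word $w$, defined in \eqref{eq:transport}\\
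$k$, $m$, $\lambda$ & number of roles, number of separating values, and their spacing\\
$L_\nu f$, $\widehat L$ & discrepancy, defined in \eqref{eq:L}, and its reported value\\
$N$, $\cN$ & node and set of nodes\\
$P$, $Q$ & conditional expectations given the spoke and given the hub\\
$(S,W,\cR)$, $V$ & pattern problem and model\\
$T$, $T'$ & types of two randomly matched players\\
$\cX$, $\cZ$, $\nu$ & hubs, spokes, and their joint measure\\
$\gamma$, $\delta$ & gaps in Propositions~\ref{pr:bclv} and~\ref{pr:test}\\
$\eta$, $\rho$ & mesh of the reports and tolerance of approximate equilibria\\
$\sigma$, $\Sigma$ & role and set of roles
\end{tabular}

\end{document}
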